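\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\smin}{s_{\min}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}

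\begin{document}

\title[Polynomials and Rational Functions of Random Matrices]{Limiting Spectral Distributions \\ of Polynomials and Rational Functions \\ of Random Matrices with Finite Variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider finitely many independent real or complex random matrices, each of which either has independent entries or is a Wigner matrix. We show that the eigenvalue distribution of any polynomial in these matrices and their adjoints converges to the Brown measure of the same polynomial in free circular and semicircular elements. The entries need neither a density nor more than two moments, and for identically distributed entries the convergence is almost sure. In particular, this proves the conjecture of Belinschi, \'Sniady and Speicher for Wigner matrices with finite variance, including Bernoulli matrices. We also prove convergence in probability for all rational expressions, which extends the results of K\"osters and Tikhomirov on sums of products of random matrices and their inverses.

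The main step is a bound for the smallest singular values of linear pencils. It is obtained by resampling a small number of entries, and it uses no arithmetic information on singular vectors.
\end{abstract}

\keywords{non-Hermitian random matrices; Brown measure; rational expressions; linear pencils; smallest singular value.}

\maketitle

\section{Introduction and Summary}

The $*$-moments of a sequence of non-Hermitian matrices do not determine its limiting eigenvalue distribution, and for a long time limit theorems were proved one model at a time. K\"osters and Tikhomirov \cite{KT}, building on \cite{GKT}, treated sums of products of independent random matrices and their inverses under a second moment condition. Their argument needs, in each summand, a matrix which occurs only once. For general polynomials in independent Gaussian or Wigner matrices, Belinschi, \'Sniady and Speicher \cite[Section 7]{BSS} conjectured that the limit is the Brown measure. This was recently proved for entries with a bounded density and a moment of order $2+\varepsilon$ \cite{CKMYZ,H2}. The aim of this paper is to remove both assumptions and to allow inverses.

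For $q=1,\dots,d_0$, let $(X^{(q)}_{ab})_{a,b\ge1}$ be independent arrays, and set
\[
X_n^{(q)}:=\big(n^{-1/2}X^{(q)}_{ab}\big)_{a,b\le n},\qquad X_n:=(X_n^{(1)},\dots,X_n^{(d_0)}).
\]
Each array is either of \emph{Girko--Ginibre type} (all entries are independent) or of \emph{Wigner type} (it is Hermitian, and the entries with $a\le b$ are independent). We assume that
\begin{equation}\label{eq:mom}
\E X^{(q)}_{ab}=0\ \text{ for all }a,b,\qquad \E|X^{(q)}_{ab}|^2=1\ \text{ for }a\ne b,
\end{equation}
that each array is either \emph{real}, or \emph{complex} in the sense that
\begin{equation}\label{eq:cx}
\sup\nolimits_{a\ne b}\big|\E (X^{(q)}_{ab})^2\big|<1,
\end{equation}
and that
\begin{equation}\label{eq:ui}
\text{the variables $|X^{(q)}_{ab}|^2$ are uniformly integrable.}
\end{equation}
This includes the setting of \cite{KT}. We speak of the \emph{i.i.d.\ case} if, in each array, the independent off-diagonal entries have a common law and the diagonal entries have a common law. Then \eqref{eq:ui} only says that the variances are finite, and \eqref{eq:cx} says that the off-diagonal law is not carried by a line.

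Let $x=(x_1,\dots,x_{d_0})$ be a $*$-free family in which $x_q$ is standard circular if the $q$th array is of Girko--Ginibre type, and standard semicircular otherwise. We write $\mu(A)$ for the empirical eigenvalue distribution of a matrix $A$, and $\mu_T$ for the Brown measure of an operator $T$.

\begin{theorem}\label{thm:poly}
Let $P$ be any non-commutative polynomial in $d_0$ variables and their adjoints. Then $\mu(P(X_n))\to\mu_{P(x)}$ weakly in probability. In the i.i.d.\ case, the convergence holds almost surely.
\end{theorem}

A \emph{rational expression} $F$ is built from complex constants, the variables and their adjoints by finitely many additions, multiplications and inversions. It is \emph{defined} at a tuple if all the required inverses exist. Call a tuple of $n\times n$ matrices \emph{admissible} if its $q$th member is real whenever the $q$th array is real, and Hermitian whenever that array is of Wigner type. Let $\cN(F)$ be the set of those $n$ for which $F$ is defined at some admissible tuple of size $n$. Outside $\cN(F)$, the matrix $F(X_n)$ does not exist.

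\begin{theorem}\label{thm:rat}
Let $F$ be a rational expression with $\cN(F)\neq\emptyset$.
\begin{enumerate}[(a)]
\item The set $\cN(F)$ contains all large even integers. It contains all large integers if every real array is of Girko--Ginibre type and its adjoint does not occur in $F$.
\item The expression $F$ is defined at $x$ in the algebra $\cM^\Delta$ of Section~\ref{sec:fp}. As $n\to\infty$ in $\cN(F)$, it is defined at $X_n$ with probability tending to one, and $\mu(F(X_n))\to\mu_{F(x)}$ weakly in probability.
\end{enumerate}
\end{theorem}

The parity restriction cannot be dropped: for a real matrix $X$ of odd size, $X-X^*$ is singular. Applying Theorem \ref{thm:rat} to $FF^*$ gives the limiting singular value distribution of $F(X_n)$ as well.

The following cases were known.

\begin{examples}\

(a) For $P=x_1$ and a Girko--Ginibre array, the i.i.d.\ case of Theorem \ref{thm:poly} is the circular law of Tao and Vu \cite{TV}.

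(b) For products, quotients and sums of these in independent Girko--Ginibre matrices, see \cite{Bo,GKT,KT,OS}.

(c) For polynomials without adjoints in complex Ginibre matrices, convergence in probability is due to Cook, Guionnet and Husson \cite{CGH} in degree two and to Han \cite{H1} in all degrees. The latter paper also allows entries with a bounded planar density and moments of all orders.

(d) Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} proved almost sure convergence for all polynomials in GUE matrices.

(e) Han \cite{H2} proved convergence in probability for all polynomials in Wigner matrices, or in i.i.d.\ matrices and their adjoints, if the entries have a bounded density and a moment of order $2+\varepsilon$. This is the closest earlier result.

(f) Collins, Mai, Miyagawa, Parraud and Yin \cite{CMMPY} treated \emph{self-adjoint} rational expressions, for which no bound on small singular values is needed once the expression is defined.
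\end{examples}

Theorem \ref{thm:poly} removes the density and the extra moment from (e), and it strengthens the conclusion to almost sure convergence. It answers the question on Bernoulli entries in \cite[Question 1.8]{H1}.

Theorem \ref{thm:rat} also settles a case left open in \cite[Section 5.8]{KT}. Let $\gamma$ be the Marchenko--Pastur law with parameter $1$, and $\gamma^{-1}$ its image under $t\mapsto1/t$.

\begin{corollary}\label{cor:powers}
Let $e_1,\dots,e_r$ be non-zero integers, $p:=\sum_i\max(e_i,0)$ and $l:=\sum_i\max(-e_i,0)$. Let $F_n^{(1)},\dots,F_n^{(m)}$ be products of the form $(X_n^{(1)})^{e_1}\cdots(X_n^{(r)})^{e_r}$ in disjoint sets of Girko--Ginibre matrices. Let $\sigma$ be the symmetric law whose image under $t\mapsto t^2$ is $\gamma^{\boxtimes p}\boxtimes(\gamma^{-1})^{\boxtimes l}$. Then $\mu(F_n^{(1)}+\dots+F_n^{(m)})$ converges weakly in probability to the Brown measure of an $R$-diagonal operator whose modulus has symmetrized law $\sigma^{\boxplus m}$.
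\end{corollary}

In \cite{KT}, one of the exponents has to be $\pm1$. For $p=1$, the law $\sigma$ is $\boxplus$-stable, and the limits are the stable laws found there.

\begin{remark}
We do not prove almost sure convergence for expressions containing inverses. Wigner matrices whose off-diagonal entries lie on a non-real line are not covered. The convergence of the spectrum as a set, proved for the GUE in \cite{CKMYZ}, is not addressed.
\end{remark}

Several ingredients have predecessors. The reduction to irreducible pencils, and a net argument which wins by a surplus of one dimension, appear in \cite{H1}. Pairing a pencil with its transpose, and the skew-symmetric example above, appear in \cite{H2}. We combine these ideas with the random rounding of Livshyts \cite{Li} and with the distinction between sparse and spread vectors of Rudelson and Vershynin \cite{RV}. The main new step is the resampling argument of Section \ref{sec:resample}, which takes the place of the density.

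Section \ref{sec:back} contains background material, and Section \ref{sec:idea} explains the idea of the proof. In Section \ref{sec:gen} we prove a general theorem on small singular values and deduce the results above. Section \ref{sec:app} collects some auxiliary inequalities.

\section{Background}\label{sec:back}

A \emph{pencil} of size $k$ is a tuple $\cL=(A_0,\dots,A_d)$ of complex $k\times k$ matrices. It is evaluated as $\cL(Y)=A_0\otimes I+\sum_{j\ge1}A_j\otimes Y_j$, and it is \emph{constant} if $A_j=0$ for all $j\ge1$. A \emph{$*$-pencil} is a pencil in our $d_0$ variables and their adjoints.

\subsection{Results from Random Matrix Theory}
Let $\nu(A)$ be the empirical singular value distribution of a matrix $A$, and $\smin(A)$ its smallest singular value.

\begin{lemma}\label{lem:sv}
For every $*$-pencil $\cL$, the measures $\nu(\cL(X_n))$ converge weakly almost surely to the law of $|\cL(x)|$.
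\end{lemma}

\begin{proof}
Changing all entries with a given value of $\min(a,b)$ changes $\cL(X_n)$ by a matrix of rank at most $2k$. By the rank inequality and the bounded differences inequality, the distribution function of $\nu(\cL(X_n))$ at any point deviates from its mean by more than $\varepsilon$ with probability at most $2e^{-c(\varepsilon)n}$. So it suffices to consider the mean. By \eqref{eq:ui} and the Hoffman--Wielandt inequality, we may truncate, centre and rescale the entries, and hence assume them bounded. Then the moment computation for asymptotic freeness applies (see \cite{Dy} and \cite[Theorem 5.4.2]{AGZ}). Only closed walks which cross each edge of a tree once in each direction contribute. Their weights involve only $\E|X_{ab}|^2=1$ and, for Girko--Ginibre arrays, $\E X_{ab}X_{ba}=0$. Hence the limit is the same as for complex Gaussian entries.
\end{proof}

We use Girko's method (see \cite{BC}) in the following form.

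\begin{lemma}\label{lem:pot}
Let $\mu_n,\mu$ be probability measures on $\C$ which integrate $\log^+|w|$. Put $\Phi_n(z):=\int\log|z-w|\,d\mu_n(w)$, and define $\Phi$ likewise from $\mu$. If $\Phi_n\to\Phi$ in Lebesgue measure on every disc $D$, then $\mu_n\to\mu$ weakly.
\end{lemma}

\begin{proof}
The functions $z\mapsto\log|z-w|-\log(1+|w|)$ are bounded in $L^2(D)$ uniformly in $w$. So there are constants $c_n$ such that $\Phi_n-c_n$ is bounded in $L^2(D)$. Convergence in measure forces $(c_n)$ to be bounded, and then $\Phi_n\to\Phi$ in $L^1(D)$. Taking Laplacians gives vague convergence, and the limit is a probability measure.
\end{proof}

\subsection{Results from Free Probability Theory}\label{sec:fp}
Let $(\cM,\tau)$ be the tracial von Neumann algebra generated by $x$. Let $\cM^\Delta$ be the set of affiliated operators $T$ with $\tau(\log^+|T|)<\infty$. For $T\in M_k(\cM)^\Delta$, the Fuglede--Kadison determinant is given by $\log\Det T:=(\tr\otimes\,\tau)(\log|T|)\in[-\infty,\infty)$. We need the following facts from Haagerup and Schultz \cite[Section 2]{HS}.
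\begin{enumerate}[(i)]
\item $\cM^\Delta$ is an algebra, and $M_k(\cM)^\Delta=M_k(\cM^\Delta)$. The determinant is multiplicative, and an operator with positive determinant is invertible in this algebra.
\item The determinant of a block triangular matrix is the product of the determinants of its diagonal blocks.
\item For $T\in\cM^\Delta$, there is a unique probability measure $\mu_T$ which integrates $\log^+|w|$ and satisfies $\log\Det(z-T)=\int\log|z-w|\,d\mu_T(w)$ for all $z$. This is the Brown measure.
\end{enumerate}

\subsection{Results on Linear Pencils}\label{sec:pencils}
The next lemma is a standard linearization; compare \cite{HMS}.

\begin{lemma}\label{lem:lin}
For each rational expression $F$ there are a $*$-pencil $\cL$, a constant row $\su$ and a constant column $\sv$ with the following property. In any unital algebra, $F$ is defined at a tuple if and only if $\cL$ is invertible there, and then $F=\su\cL^{-1}\sv$. If $F$ contains no inversion, $\cL$ is upper triangular with unit diagonal.
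\end{lemma}

\begin{proof}
For a constant or a letter $y$, take $\left(\begin{smallmatrix}1&-y\\0&1\end{smallmatrix}\right)$, whose inverse has $y$ in the upper right corner. For $F+F'$, $FF'$ and $F^{-1}$, take
\[
\cL\oplus\cL',\qquad
\begin{pmatrix}\cL&-\sv\su'\\0&\cL'\end{pmatrix}\oplus\cL\oplus\cL',\qquad
\begin{pmatrix}0&-\su\\ \sv&\cL\end{pmatrix}\oplus\cL .
\]
The corresponding rows are $(\su,\su')$, $(\su,0,0,0)$ and $(1,0,0)$. The columns have the blocks $(\sv,\sv')$, $(0,\sv',0,0)$ and $(1,0,0)$.
\end{proof}

Wherever $F$ is defined, we have
\begin{equation}\label{eq:schur}
\cL_z:=\begin{pmatrix}z&\su\\ \sv&\cL\end{pmatrix}
=\begin{pmatrix}1&\su\cL^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}z-F&0\\0&\cL\end{pmatrix}
\begin{pmatrix}1&0\\ \cL^{-1}\sv&1\end{pmatrix}.
\end{equation}

For a real or complex subspace $U\subset\C^k$, put $U^+:=\sum_{j\ge0}A_jU$ and $f(U):=\dim_\R U^+-\dim_\R U$. Then
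\begin{equation}\label{eq:sub}
f(U+U')+f(U\cap U')\le f(U)+f(U').
\end{equation}
The pencil is \emph{full} if $f\ge0$ on all complex subspaces. This holds if it is invertible at some tuple of matrices. It also holds for direct sums of full pencils, as one sees by applying fullness to the projection of $U$ on one summand and to its intersection with the other. For a full pencil, a non-zero complex subspace with $f(U)=0$ is called \emph{critical}. By \eqref{eq:sub}, sums and non-zero intersections of critical subspaces are critical. A full pencil is \emph{irreducible} if $\C^k$ is its only critical subspace. Two pencils are \emph{equivalent} if $\cL'=B'\cL B^{-1}$ with constant invertible $B,B'$.

Choosing bases adapted to a critical subspace $U$ and to $U^+$, and iterating, we see that every full pencil is equivalent to a block triangular pencil with irreducible diagonal blocks. We fix such a form and call these its \emph{blocks}. The blocks of a $*$-pencil are $*$-pencils.

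Irreducibility means that $\dim U+\dim W<k$ whenever $U,W$ are non-zero complex subspaces with $W^TA_jU=0$ for all $j\ge0$. It is therefore preserved by transposition. A non-zero vector killed by $A_1,\dots,A_d$ spans a critical subspace. Hence a constant irreducible pencil is a non-zero scalar, while a non-constant one satisfies
\begin{equation}\label{eq:ker}
\bigcap\nolimits_{j\ge1}\ker A_j=0\qquad\text{and}\qquad\sum\nolimits_{j\ge1}A_j\C^k=\C^k .
\end{equation}

The next lemma is Schur's lemma for stable quiver representations \cite{Ki}. We include the proof.

\begin{lemma}\label{lem:schur}
Let $\cL_1,\dots,\cL_p$ be irreducible pencils on spaces $V_1,\dots,V_p$, and let $U$ be critical for their direct sum. Then there are a set $I$ and matrices $B_{li}$ such that
\[
U=\Big\{y: y_l=\sum\nolimits_{i\in I}B_{li}y_i\ \text{ for all }l\notin I\Big\}.
\]
Each non-zero $B_{li}$ is invertible and satisfies $\cL_lB_{li}=B'_{li}\cL_i$ for some invertible $B'_{li}$.
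\end{lemma}

\begin{proof}
Let $J$ be maximal such that $V_J:=\bigoplus_{l\in J}V_l$ meets $U$ trivially, and let $I$ be its complement. For $i\in I$, the space $(U+V_J)\cap V_i$ is non-zero, hence critical, hence equal to $V_i$. So $U$ has the stated form. The graph $U\cap(V_i+V_J)$ is critical. Its $+$-space therefore has dimension $\dim V_i$ and projects onto $V_i$, so it is a graph too. This gives $\cL_lB=B'\cL_i$ for $B:=B_{li}$ and some $B'$.

Now $(\im B)^+=\im B'$, so $\rank B'\ge\rank B$. Since $(\ker B)^+\subset\ker B'$, the space $\ker B$ is zero or critical. Thus, if $B\ne0$, then $B$ is injective and $\rank B'=\rank B$. Hence $\im B$ is critical, and $B$ and $B'$ are invertible.
\end{proof}

\section{The Idea of the Proof}\label{sec:idea}

This section is informal and is not used later. By \eqref{eq:schur}, the problem is to show that an irreducible pencil $L=\cL(X_n)$ has no extremely small singular value. Suppose that it has one, with singular vectors $v$ and $w$. If these vectors are spread out, resampling one entry changes $w^TLv$ by about $n^{-3/2}$, and resampling $m$ entries changes it by about $\sqrt m\,n^{-3/2}$. As long as the other singular values are much larger, the small one follows $w^TLv$.

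The resampled matrix $L'$ and the original matrix $L$ are exchangeable. Seen from $L'$, a random walk with $m$ steps has to end close to a prescribed point. This is unlikely, whatever the arithmetic structure of the steps. The argument fails only if $w^TLv$ does not depend on the entries, and we show that this forces skew-symmetry.

The resulting probability is only a small negative power of $n$. For almost sure convergence we use $M$ values of $z$ at once. The walk is then $M$-dimensional, and the probability becomes summable when $M$ is large.

\section{A General Theorem on Small Singular Values}\label{sec:gen}

\subsection{Overview}
We introduce real coordinates in Section \ref{sec:frame} and state the theorem in Section \ref{sec:state}. Section \ref{sec:null} describes approximate null vectors. This description is used in Section \ref{sec:inter} to count small singular values, and in Section \ref{sec:steps} to show that the walk above is non-degenerate. Sections \ref{sec:resample} and \ref{sec:final} complete the proofs.

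\subsection{General Framework}\label{sec:frame}
Split each $X_n^{(q)}$ into real and imaginary parts, and these into symmetric and skew-symmetric parts. Omit the parts which vanish because the array is real or Hermitian. This yields real matrices $Y_1,\dots,Y_d$ with $Y_j^T=\epsilon_jY_j$, where $\epsilon_j=\pm1$, and every $*$-pencil becomes a pencil in $Y$. The vectors
\[
\xi_{ab}:=\sqrt n\,\big(Y_j(a,b)\big)_{j\le d}\in\R^d\qquad(a\le b)
\]
are independent, centred and uniformly square-integrable. For $a<b$, their covariance matrices are bounded below by a fixed positive multiple of the identity, by \eqref{eq:mom} and \eqref{eq:cx}. Put $\xi_{ba}:=\xi_{ab}$. We write $L:=\cL(Y)$ and $v=(v_1,\dots,v_n)$ with $v_a\in\C^k$, so that
\[
(Lv)_a=A_0v_a+n^{-1/2}\sum\nolimits_b\sum\nolimits_{j\ge1}\pm\,\xi_{ab}^{(j)}A_jv_b ,
\]
with the sign $\epsilon_j$ if $b<a$, and $+$ otherwise.

Fix $K>\sup\E|\xi_{ab}|^2$ and put
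\[
\Omega_n=\Omega_n(K):=\Big\{\sum\nolimits_{a\le b\le n}|\xi_{ab}|^2\le Kn^2\Big\}.
\]
By the laws of large numbers, $\PP(\Omega_n)\to1$, and in the i.i.d.\ case $\Omega_n$ occurs for all large $n$ almost surely. On $\Omega_n$ we have $\|L\|_\HS^2\le Cn$. Here and below, $C,c>0$ may depend on the pencils, the arrays and $K$, and $n$ is large. A probability is \emph{negligible} if it is $O(n^{-A})$ for every $A$.

With $\epsilon_0:=1$, let $\cL^\dagger:=(\epsilon_jA_j^T)_{j\ge0}$, so that $\cL^\dagger(Y)=L^T$. We call $\cL$ \emph{skew} if it is equivalent to a pencil with $\cL^\dagger=-\cL$. In that case $L$ is singular whenever $kn$ is odd. Two pencils $\cL,\cL'$ are \emph{related} if $\cL'$ is equivalent to $\cL$ or to $\cL^\dagger$.

\subsection{Statement of the Theorem}\label{sec:state}
Let $N(t)$ be the number of singular values of $L$ in $[0,t]$.

\begin{theorem}\label{thm:small}\
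\begin{enumerate}[(a)]
\item Let $\cL$ be a non-constant irreducible pencil of size $k$. On $\Omega_n$, apart from an event of probability $O(n^{-2})$,
\begin{equation}\label{eq:count}
N(t)\le Cnt\ \text{ for all }t\ge n^{-9/10},\qquad N(n^{-11/10})\le80k .
\end{equation}
\item Let $\cL_1,\dots,\cL_M$ be pairwise unrelated, non-constant, irreducible pencils of sizes $k_i\le k$. If $k_in$ is even for each skew $\cL_i$, then
\[
\PP\Big(\Omega_n\cap\big\{\smin(L_i)\le n^{-3/2}\text{ for all }i\le M\big\}\Big)\le C\big(n^{-c_kM}+n^{-2}\big),
\]
where $c_k>0$ depends only on $k$.
\end{enumerate}
\end{theorem}

\subsection{On Approximate Null Vectors}\label{sec:null}
The \emph{profile} of a unit vector $v$ is the measure $\frac1n\sum_b\delta_{\sqrt n\,v_b}$ on $\C^k$. Profiles have second moment one, so they form a weakly relatively compact set. We call $v$ \emph{$\delta$-null} if $\sum_{a\ne a_0}|(Lv)_a|^2\le\delta^2$ for some index $a_0$.

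\begin{lemma}\label{lem:net}
Suppose that $\bigcap_{j\ge1}\ker A_j=0$. Let $\pi$ be a probability measure on $\C^k$, and let $U$ be the real span of its support. If $U=0$ or $f(U)>0$, there are $\delta>0$ and an open neighbourhood $\cO$ of $\pi$ such that
\[
\PP\big(\Omega_n\cap\{\text{some $\delta$-null unit vector has its profile in }\cO\}\big)\le e^{-cn}.
\]
\end{lemma}

\begin{proof}
All subspaces and dimensions in this proof are real, and constants do not depend on $\delta$. Put $E:=\sum_{j\ge1}A_jU$, $p:=\dim E$ and $U_1:=U\cap A_0^{-1}E$. Use orthonormal coordinates on $\C^k=\R^{2k}$ adapted to $U_1\subset U$. We require that all $\pi'\in\cO$ satisfy $\int\min(1,\dist(\cdot,U))\,d\pi'<\delta^2$.

\emph{Rounding.} Suppose that $\Omega_n$ occurs and that $v$ is as in the statement. Round the coordinates of $\sqrt n\,v$ independently and without bias to neighbouring points of $\delta\mathbb Z$, and call the result $y$. With respect to the rounding, the mean of $\|L(y-\sqrt n\,v)\|^2$ is at most $2\delta^2\|L\|_\HS^2$. The mean number of indices with $y_b\notin U$ is at most $2k\delta n$. By Markov's inequality, there are therefore a lattice vector $y$ and a set $S\ni a_0$ such that $|y_b-\sqrt n\,v_b|\le C\delta$ for all $b$, and
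\begin{equation}\label{eq:round}
|S|\le C\delta n,\qquad y_b\in U\ \ (b\notin S),\qquad \sum\nolimits_{a\notin S}|(Ly)_a|^2\le C\delta^2n .
\end{equation}
In particular, $\frac12\sqrt n\le\|y\|\le2\sqrt n$. By \eqref{eq:lattice}, the number of possible pairs $(S,y_S)$ is at most $\exp(Cn\delta\log(1/\delta))$. Fix one of them.

\emph{The case $U=0$.} Here $y$ vanishes outside $S$. The vectors $Z_a:=(Ly)_a$, $a\notin S$, are independent and centred, and $\E|Z_a|^2\ge c$ by the assumption on the kernels. The variables $|Z_a|^2$ are uniformly integrable. Indeed, each $\xi_{ab}$ is the sum of a bounded centred part and a centred part of small variance, and the bounded parts give a sum with bounded fourth moment. It follows that $\PP(|Z_a|\ge c)\ge c$. For small $\delta$, Hoeffding's inequality shows that \eqref{eq:round} has probability at most $e^{-cn}$. A union bound over $(S,y_S)$ finishes this case.

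\emph{The case $f(U)>0$.} Since $\dim U^+=p+\dim U-\dim U_1$, we have $\dim U_1\le p-1$. Choose a basis $\eta_1,\eta_2,\dots$ of $U$ in the support of $\pi$. Choose $\rho>0$ so small that the balls $B(\eta_i,2\rho)$ are disjoint and that
\[
\sum\nolimits_i\sum\nolimits_{j\ge1}\langle u,A_j\eta_i'\rangle^2\ge c\qquad\text{for all unit }u\in E\text{ and all }\eta_i'\in B(\eta_i,2\rho).
\]
Choose a small $\theta>0$ such that $\pi(B(\eta_i,\rho))>2\theta$ for all $i$, and require the same of all $\pi'\in\cO$. If $\delta$ is small, there is then a set $J\subset S^c$ which consists, for each $i$, of $\lceil\theta n\rceil$ indices $b$ with $y_b\in B(\eta_i,2\rho)$. We may assume that $|S|+|J|\le n/(2p)$.

Condition on all $\xi_{ab}$ with an index in $S$. Let $Q$ be the orthogonal projection onto $E$. For $a\notin S$,
\[
(I-Q)(Ly)_a=(I-Q)A_0y_a+g_a,
\]
where $g_a$ is now fixed. The map $(I-Q)A_0$ has kernel $U_1$ on $U$. Hence \eqref{eq:round} confines the components of $(y_a)_{a\notin S}$ in $U\ominus U_1$ to a fixed ball of radius $C\delta\sqrt n$. By \eqref{eq:lattice}, the vector $y$ belongs to a fixed list of at most $C^n\delta^{-(p-1)n}$ vectors.

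Take a vector $y$ from this list which admits a set $J$ as above, and fix such a set. Condition further on everything except the $\xi_{ab}$ with $a\notin S\cup J$ and $b\in J$. The vectors $Q(Ly)_a$, $a\notin S\cup J$, are then independent. By Lemma \ref{lem:sb}, $\PP(|Q(Ly)_a|\le\lambda)\le C\lambda^p$ for $\lambda\ge n^{-1/2}$, so that $\E\exp(-|Q(Ly)_a|^2/\delta^2)\le C\delta^p$. By Markov's inequality, \eqref{eq:round} has conditional probability at most
\[
e^{Cn}(C\delta^p)^{n-|S|-|J|}\le C^n\delta^{(p-1/2)n}.
\]
Summing over the list and over $(S,y_S)$ gives $C^n\delta^{n/2}$, which suffices for small $\delta$.
\end{proof}

\begin{proposition}\label{prop:null}
Let $\cL$ be full with $\bigcap_{j\ge1}\ker A_j=0$. There are events $\Omega_n^{\cL}\subset\Omega_n$, with $\PP(\Omega_n\setminus\Omega_n^\cL)$ negligible, which have the following property. Take, along any sequence $n\to\infty$, outcomes in $\Omega_n^\cL$ and $o(1)$-null unit vectors whose profiles converge to a measure $\pi$. Then the complex span of the support of $\pi$ is critical.
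\end{proposition}

\begin{proof}
The space of probability measures is separable and metrizable. So countably many of the neighbourhoods from Lemma \ref{lem:net} cover all measures to which that lemma applies. Remove from $\Omega_n$ the first $i(n)$ corresponding events, where $i(n)\to\infty$ so slowly that their total probability is at most $e^{-\sqrt n}$. For a limit $\pi$ as in the statement, the real span $U$ then satisfies $U\ne0$ and $f(U)\le0$. By \eqref{eq:sub},
\[
f(U+\mathrm iU)+f(U\cap\mathrm iU)\le2f(U)\le0 .
\]
Both terms on the left are non-negative, so $U+\mathrm iU$ is critical.
\end{proof}

\begin{corollary}\label{cor:spread}
Let $\cL$ be non-constant and irreducible. There is $c>0$ such that on $\Omega_n^\cL$, every $c$-null unit vector $v$ satisfies
\begin{equation}\label{eq:spread}
\#\{b:\sqrt n\,|u^*v_b|\ge c\}\ge cn\qquad\text{for all unit vectors }u\in\C^k .
\end{equation}
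\end{corollary}

\begin{proof}
Otherwise compactness gives a limiting profile which is carried by a hyperplane. But the only critical subspace is $\C^k$.
\end{proof}

\subsection{On the Number of Small Singular Values}\label{sec:inter}

\begin{proof}[Proof of Theorem \ref{thm:small}\,(a)]
Let $t\le c$, with $c$ from Corollary \ref{cor:spread}. Suppose that $\Omega_n^\cL$ occurs and that $N(t)\ge r+k$. There is a $kn\times r$ matrix $W$ with orthonormal columns and $\|W^*L\|\le t$. One of its $k\times r$ blocks satisfies $\|W_a\|^2\ge r/(kn)$.

The minor of $L$ obtained by deleting the $a$th block row and column has at least $r$ singular values in $[0,t]$. Let $V$ consist of $r$ corresponding orthonormal right singular vectors, chosen as a function of the minor and extended by $V_a:=0$. Every unit vector in the range of $V$ satisfies \eqref{eq:spread}. Since $\|W^*LV\|\le t$, and since $LV$ has norm at most $t$ outside its $a$th block, we get $\|W_a^*(LV)_a\|\le2t$. So there is a unit vector $u\in\C^k$ for which
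\[
Z:=\sqrt n\,u^*(LV)_a=\sum\nolimits_{b\ne a}\sum\nolimits_{j\ge1}\pm\,\xi^{(j)}_{ab}\,u^*A_jV_b
\]
has norm at most $2\sqrt k\,nt/\sqrt r$. As $\|L\|\le C\sqrt n$, we may take $u$ from a fixed $n^{-2}$-net of cardinality $Cn^{4k}$, and then
\begin{equation}\label{eq:Z}
|Z|\le2\sqrt k\,nt/\sqrt r+C/n .
\end{equation}
There are at most $Cn^{4k+1}$ pairs $(a,u)$. Fix one, and condition on a minor for which all unit vectors in the range of $V$ satisfy \eqref{eq:spread}. By \eqref{eq:ker}, $|A_j^*u|\ge c$ for some $j\ge1$. It remains to bound the probability of \eqref{eq:Z}.

\emph{The case $t=n^{-11/10}$, $r=79k$.} Write $\sqrt n\,Z^T=\sum_bT_b\xi_{ab}$ with $r\times d$ matrices $T_b$. We have $\sum_b\|T_b\|^2\le Cn$, so at most $C\delta^2n$ of them have norm above $1/\delta$. By \eqref{eq:spread}, Lemma \ref{lem:sb} therefore applies for some fixed $\delta$. It bounds the probability of \eqref{eq:Z} by $Cn^{-r/10}$, and $4k+1-79k/10\le-2$.

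\emph{The case $t\ge n^{-9/10}$, $r=\lceil C_1nt\rceil$.} Let $\xi'_{ab}$ be independent copies and $\varepsilon_b$ independent random signs. We may replace $\xi_{ab}$ by $\frac12(\xi_{ab}+\xi'_{ab})+\frac12\varepsilon_b(\xi_{ab}-\xi'_{ab})$ without changing its law. Put
\[
\zeta_b:=\tfrac12(\xi_{ab}-\xi_{ab}')\mathbf 1_{\{|\xi_{ab}-\xi'_{ab}|\le K_1\}},\qquad
z_b:=\sum\nolimits_{j\ge1}\pm\,\zeta_b^{(j)}u^*A_jV_b ,
\]
with $K_1$ so large that the covariances of the $\zeta_b$ are bounded below. The variables $|z_b|^2$ are independent and bounded by $C$. By \eqref{eq:spread}, applied to each column of $V$, their sum has mean at least $cr$. So the sum is at least $cr/2$, except with probability $e^{-cr}$.

Now condition on all $\xi_{ab},\xi'_{ab}$ and on the signs with $\zeta_b=0$. Then $Z=g+\sum_b\varepsilon_bz_b$ with $g$ fixed. Its norm is a convex function of the signs, and it is $C$-Lipschitz because $V$ is an isometry. Moreover $\E|Z|^2\ge\sum_b|z_b|^2$. By Talagrand's inequality \eqref{eq:tal}, $\PP(|Z|\le c\sqrt r)\le Ce^{-cr}$, with $c$ independent of $C_1$. For large $C_1$, \eqref{eq:Z} implies $|Z|\le c\sqrt r$. Since $r\ge n^{1/10}$, the resulting probability is negligible.

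A union bound over dyadic values of $t$ completes the proof, the claim being trivial for $t\ge c/2$.
\end{proof}

\subsection{On the Influence of a Single Entry}\label{sec:steps}
Let $\cL_1,\dots,\cL_M$ be as in Theorem \ref{thm:small}\,(b), with coefficients $A_j^{(i)}$. We assume that the skew ones are normalized so that $\cL_i^\dagger=-\cL_i$. Given unit vectors $v^i,w^i$ and indices $a<b$, define the $M\times d$ matrix $T_{ab}$ by
\begin{equation}\label{eq:T}
T_{ab}(i,j):=n\Big((w^i_a)^TA^{(i)}_jv^i_b+\epsilon_j(w^i_b)^TA^{(i)}_jv^i_a\Big).
\end{equation}
Thus the vector $((w^i)^TL_iv^i)_{i\le M}$ depends on $\xi_{ab}$ through the term $n^{-3/2}T_{ab}\xi_{ab}$.

\begin{proposition}\label{prop:steps}
There is $\delta>0$ such that the following holds on $\Omega_n$, apart from an event of negligible probability. Let $v^i,w^i$ be any unit vectors with $\|L_iv^i\|\le\delta$ and $\|L_i^Tw^i\|\le\delta$, and with $v^i\perp w^i$ whenever $\cL_i$ is skew. Then
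\[
\binom n2^{-1}\sum_{a<b:\ \|T_{ab}\|\le1/\delta}T_{ab}T_{ab}^*\ \ge\ 2\delta I_M .
\]
\end{proposition}

\begin{proof}
We work on the events of Proposition \ref{prop:null} for all $\cL_i$, all $\cL_i^\dagger$, and their direct sum. Suppose that the claim fails along a sequence with $\delta\to0$. Passing to a subsequence, we may assume that the joint laws $\frac1n\sum_b\delta_{\sqrt n(v^i_b,w^i_b)_{i\le M}}$ converge to a measure $\pi$, and that the unit vectors in $\C^M$ which violate the inequality converge to a unit vector $\alpha$. Define the bilinear forms
\[
\beta_{ij}\big((y,z),(y',z')\big):=z^TA_j^{(i)}y'+\epsilon_j\,z'^TA^{(i)}_jy
\]
on the $i$th pair of summands. For each $j\ge1$, the form $\sum_i\bar\alpha_i\beta_{ij}$ vanishes $\pi\otimes\pi$-almost everywhere. Hence it vanishes on $U\times U$, where $U$ is the complex span of the support of $\pi$.

By Proposition \ref{prop:null}, $U$ is critical for the direct sum, and it projects onto each of the $2M$ summands. The pencils are unrelated, so Lemma \ref{lem:schur} gives $U=\bigoplus_iU_i$, where $U_i$ lies in the $i$th pair of summands. Moreover, $U_i$ is either the whole pair, or the graph $\{(y,By)\}$ of an invertible matrix with $\cL_i^\dagger B=B'\cL_i$.

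Fix $i$ with $\alpha_i\ne0$, and drop it from the notation. The forms $\beta_j$, $j\ge1$, vanish on $U_i\times U_i$. If $U_i$ were the whole pair, the pencil would be constant. So $U_i$ is a graph, and
\begin{equation}\label{eq:B}
B^TA_j+\epsilon_jA_j^TB=0
\end{equation}
for $j\ge1$. Thus $(B^T+B')A_j=0$ for $j\ge1$, and $B'=-B^T$ by \eqref{eq:ker}. Consequently \eqref{eq:B} also holds for $j=0$. This says that $(B^T\cL)^\dagger=-B^T\cL$, so $\cL$ is skew.

By our normalization, \eqref{eq:B} now reads $A_jB=B^TA_j$ for all $j\ge0$. For an eigenvalue $\lambda$ of $B$, every $A_j$ maps $\ker(B-\lambda)$ into $\ker(B^T-\lambda)$, which has the same dimension. Irreducibility gives $B=\lambda I$. The vectors $w-\lambda v$ have norm at least one, and $\|L(w-\lambda v)\|\to0$ because $L^T=-L$. After normalization, their profiles converge to $\delta_0$. This contradicts Proposition \ref{prop:null}.
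\end{proof}

\subsection{Proof of Theorem \ref{thm:small}\,(b)}\label{sec:resample}
Normalize the skew pencils as in Section \ref{sec:steps}. This changes their singular values by bounded factors, so we have to bound the probability that $\Omega_n$ occurs and $\smin(L_i)\le Cn^{-3/2}$ for all $i$. By part (a), we may assume that \eqref{eq:count} holds for all $L_i$.

\emph{Step 1: A gap.} Put $R:=80k$. For $\ell=0,\dots,2R$, let $\kappa_\ell:=20^{\ell-2R}/100$ and $m_\ell:=\lceil n^{\kappa_\ell}\rceil$. The intervals
\[
\big(m_\ell^{1/3}n^{-3/2},\ m_\ell^6n^{-3/2}\big]
\]
are disjoint and lie below $n^{-11/10}$. Each $L_i$ has singular values in at most $R$ of them. So one of these intervals contains no singular value of at least $M/2$ of the matrices. By a union bound, we may fix $\ell$ and the corresponding set $I$ of indices, with $|I|\ge M/2$. Put
\[
m:=m_\ell,\quad t:=m^{1/3}n^{-3/2},\quad s:=m^6n^{-3/2},\quad h:=mn^{-1/2},\quad\tau:=h^3/s=m^{-3}.
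\]
Let $\mathcal B$ be the event that $\Omega_n$ occurs and that each $L_i$, $i\in I$, satisfies \eqref{eq:count}, has $\smin(L_i)\le t$, and has no singular value in $(t,s]$. It suffices to show that $\PP(\mathcal B)\le Cm^{-|I|/6}$, for then we may take $c_k:=\kappa_0/12$.

\emph{Step 2: Resampling.} Let $\cE$ be an independent, uniformly random set of $m$ pairs $a<b$. Obtain $\xi'$ from $\xi$ by replacing the vectors $\xi_e$, $e\in\cE$, with independent copies. Then $(\xi,\xi',\cE)$ and $(\xi',\xi,\cE)$ have the same law.

Fix $i\in I$ and drop it from the notation. Let $L'$ be the matrix built from $\xi'$, and $\Delta:=L'-L$. Let $\Pi$ be the projection onto the blocks whose index occurs in $\cE$, so that $\Delta=\Pi\Delta\Pi$. Let $Q_V$ and $Q_W$ be the projections onto the right and left singular spaces of $L$ for the singular values in $[0,t]$. Let $G$ be the inverse of $L$ on the remaining singular spaces, extended by zero, so that
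\[
GL=I-Q_V,\qquad LG=I-Q_W .
\]
On $\mathcal B$, we have $\|G\|\le1/s$. Also, \eqref{eq:count} gives
\[
\tr Q_V=\tr Q_W\le R,\qquad \tr|G|\le R/s+Cn^{6/5}\le(R+1)/s .
\]

Condition on $\xi\in\mathcal B$. For every positive semidefinite $H$ we have $\E\tr(\Pi H)\le(2m/n)\tr H$. Moreover $\E\sum_{e\in\cE}|\xi_e'-\xi_e|^2\le Cm$. By Markov's inequality, with conditional probability $1-O(1/m)$, we have $\xi'\in\Omega_n(4K)$ and, for all $i\in I$,
\[
\|\Delta\|\le h,\qquad\tr(\Pi Q_V),\ \tr(\Pi Q_W)\le h^2,\qquad\tr(\Pi|G|),\ \tr(\Pi|G^*|)\le h^2/s .
\]
Call this event $\mathcal A$. Then $\PP(\mathcal B)\le2\PP(\mathcal A\cap\mathcal B)$. By the polar decomposition of $G$, on $\mathcal A\cap\mathcal B$ we have
\begin{equation}\label{eq:pert}
\|\Pi Q_V\|,\|\Pi Q_W\|\le h,\qquad\|\Pi G\|,\|G\Pi\|\le h/s,\qquad\|\Pi G\Pi\|\le h^2/s .
\end{equation}

\emph{Step 3: Perturbation.} Choose unit vectors $v',w'$, as functions of $\xi'$ alone, with
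\[
\|L'v'\|=\|L'^Tw'\|=\smin(L').
\]
In the skew case we choose them orthogonal. This is possible because $L'^T=-L'$ has even order, so that all its singular values have even multiplicity \cite{Yo}. We claim that on $\mathcal A\cap\mathcal B$,
\begin{equation}\label{eq:claim}
\smin(L')\le3h^3\qquad\text{and}\qquad|w'^TLv'|\le2t .
\end{equation}

Since $\|\Pi G\Pi\Delta\|\le\tau<1$, the matrix $I+G\Delta$ is invertible. Take a unit vector $v$ in the range of $Q_V$, and solve $\tilde v=v-G\Delta\tilde v$. The range of $G$ is orthogonal to $v$, so $\|\tilde v\|\ge1$. Also $\|\Pi\tilde v\|\le h+\tau\|\Pi\tilde v\|$, so $\|\Pi\tilde v\|\le2h$. Finally, $L'\tilde v=Lv+Q_W\Delta\tilde v$ has norm at most $t+2h^3\le3h^3$. This proves the first bound.

For the second, put $y:=(I-Q_V)v'=GL'v'-G\Delta v'$. By \eqref{eq:pert},
\[
\|\Pi y\|\le3\tau h+\tau\|\Pi v'\|,\qquad\|\Pi v'\|\le h+\|\Pi y\|,\qquad\|y\|\le3\tau+(h^2/s)\|\Pi v'\| .
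\]
Since $\tau\to0$, it follows that $\|\Pi v'\|\le2h$, $\|\Pi y\|\le5\tau h$ and $\|y\|\le5\tau$. The same argument for the transposed matrices gives $\|\Pi w'\|\le2h$. Therefore
\[
|w'^TLv'|\le|w'^TLQ_Vv'|+|w'^TL'y|+|w'^T\Delta y|\le t+15\tau h^3+10\tau h^3 .
\]
As $\tau h^3=n^{-3/2}=o(t)$, this proves \eqref{eq:claim}.

\emph{Step 4: Reversal.} Now condition on $\xi'$. Then $\cE$ is uniform, and given $\cE$ the vectors $\xi_e$, $e\in\cE$, are independent with their original laws. Form the matrices $T_e$ in \eqref{eq:T} from the vectors $v',w'$ belonging to the indices $i\in I$. They depend only on $\xi'$. We have
\[
\big(w'^TL_iv'\big)_{i\in I}=g+n^{-3/2}\sum\nolimits_{e\in\cE}T_e\xi_e ,
\]
where $g$ depends only on $\xi'$ and $\cE$.

On $\mathcal A\cap\mathcal B$, we have $\xi'\in\Omega_n(4K)$ and $\smin(L_i')\le3h^3\to0$. Discarding an event of negligible probability, we may thus assume that the conclusion of Proposition \ref{prop:steps} holds for the $T_e$. Apply Hoeffding's inequality for sampling without replacement \cite{Ho} to each matrix entry. It shows that
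\[
\sum\nolimits_{e\in\cE:\ \|T_e\|\le1/\delta}T_eT_e^*\ge\delta m\,I_{|I|}
\]
except with probability $Ce^{-cm}$. For such $\cE$, Lemma \ref{lem:sb} with $\lambda=2\sqrt M\,m^{1/3}$ shows that \eqref{eq:claim} holds for all $i\in I$ with probability at most $Cm^{-|I|/6}$. Hence $\PP(\mathcal A\cap\mathcal B)\le Cm^{-|I|/6}$, as required. \qed

\subsection{Proof of Theorems \ref{thm:poly} and \ref{thm:rat}}\label{sec:final}

\begin{lemma}\label{lem:det}
Let $\cL$ be a full $*$-pencil. Then $\Det\cL(x)>0$. Almost surely,
\begin{equation}\label{eq:det}
\tfrac1n\log|\det\cL(X_n)|\to\log\Det\cL(x)
\end{equation}
along the set of those $n$ for which $\Omega_n$ occurs and every non-constant block of $\cL$ has $\smin>n^{-3/2}$.
\end{lemma}

\begin{proof}
Both determinants factor over the blocks, and constant blocks are non-zero scalars. So we may assume that $\cL$ is non-constant and irreducible. By the Borel--Cantelli lemma, almost surely \eqref{eq:count} holds for all large $n$ for which $\Omega_n$ occurs. By Lemma \ref{lem:sv}, the law of $|\cL(x)|$ therefore gives mass at most $Ct$ to $[0,t)$, so that $\Det\cL(x)>0$. For the values of $n$ in the statement and for $\eta<1/2$, the measure $\nu_n:=\nu(L)$ satisfies
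\[
\int t^2\,d\nu_n\le C,\qquad\int_{[0,\eta]}|\log t|\,d\nu_n\le C\eta\log(1/\eta)+Cn^{-9/10}\log n .
\]
So the logarithm is uniformly integrable, and Lemma \ref{lem:sv} gives \eqref{eq:det}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rat}]
Take $\cL$ from Lemma \ref{lem:lin}. It is full because $\cN(F)\ne\emptyset$. By Lemma \ref{lem:det}, $\cL(x)$ is invertible, so $F$ is defined at $x$.

Let $\cN'$ be the set of those $n$ for which $k_in$ is even for every skew block, where $k_i$ is the size of the block. Then $\cN'$ contains $\cN(F)$ and all even integers. By Theorem \ref{thm:small}\,(b) with $M=1$, the convergence \eqref{eq:det} holds in probability along $\cN'$. In particular, $F$ is defined at $X_n$ with probability tending to one along $\cN'$, so all large elements of $\cN'$ belong to $\cN(F)$.

Under the additional assumption in (a), there are no skew blocks. Indeed, write out $A\otimes X+A'\otimes X^*$ in real coordinates, for a complex array $X$, or for a real Girko--Ginibre array with $A'=0$. Each coefficient $A_j$, $j\ge1$, is then a non-zero multiple of a coefficient $A_{j'}$ with $\epsilon_{j'}=-\epsilon_j$. This property passes to blocks and to equivalent pencils. If $\cL^\dagger=-\cL$, these coefficients are both symmetric and skew-symmetric, and hence zero. Then $\cL$ is constant, and a non-zero scalar is not skew. This proves (a).

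For each $n\in\cN(F)$, fix an admissible tuple at which $F$ is defined. Let $z$ lie outside the countable set of all eigenvalues of these values of $F$. By \eqref{eq:schur}, $\cL_z$ is invertible at each of these tuples. The preceding argument therefore gives \eqref{eq:det} for $\cL_z$, in probability along $\cN(F)$. Subtracting \eqref{eq:det} for $\cL$ and using \eqref{eq:schur}, we get
\[
\Phi_n(z):=\tfrac1n\log|\det(z-F(X_n))|\ \to\ \Phi(z):=\log\Det(z-F(x))
\]
in probability. By Fubini's theorem, every subsequence has a further subsequence along which, almost surely, $\Phi_n\to\Phi$ in measure on every disc. Lemma \ref{lem:pot} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Convergence in probability is a special case of Theorem \ref{thm:rat}, so consider the i.i.d.\ case. The pencil $\cL$ of $P$ has determinant one, so $\Phi_n(z)=\frac1n\log|\det\cL_z(X_n)|$. For $z\ne P(0)$, the pencil $\cL_z$ is invertible at the zero tuple of size one. Hence it is full, and its skew blocks have even size.

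We claim that a given non-constant irreducible pencil $(A_0,\dots,A_d)$ is equivalent to a block of $\cL_z$ for only finitely many $z$. By \eqref{eq:ker}, there are complex square matrices $Z_j$ with $A_0+\sum_{j\ge1}A_jZ_j^T=0$. At the tuple $Z$, the pencil annihilates $\sum_ie_i\otimes e_i$. If it is equivalent to a block of $\cL_z$, then $\cL_z(Z)$ is singular. By the algebraic identity \eqref{eq:schur}, $z$ is then an eigenvalue of $P$, written in the variables $Y_j$ and evaluated at $Z$. This proves the claim. So for each $z\neq P(0)$, there are only finitely many $z'\ne P(0)$ such that $\cL_z$ and $\cL_{z'}$ have related non-constant blocks.

Let $k$ be the size of $\cL_z$, and choose $M\ge2/c_k$. Suppose that $z_1,\dots,z_M\ne P(0)$ and that no two of the pencils $\cL_{z_i}$ have related non-constant blocks. Apply Theorem \ref{thm:small}\,(b) to every choice of one non-constant block from each $\cL_{z_i}$. By the Borel--Cantelli lemma, almost surely, for all large $n$ there is an index $i$ such that all non-constant blocks of $\cL_{z_i}$ have $\smin>n^{-3/2}$. Since $\Omega_n$ occurs eventually, Lemma \ref{lem:det} gives
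\begin{equation}\label{eq:min}
\min_{i\le M}|\Phi_n(z_i)-\Phi(z_i)|\to0\qquad\text{almost surely}.
\end{equation}

The set of tuples in $\C^M$ for which \eqref{eq:min} fails is measurable. If it had positive measure, Fubini's theorem would allow us to choose one of its points coordinate by coordinate, avoiding finitely many values at each step. This would contradict what we have just shown. Hence, almost surely, the convergence in \eqref{eq:min} holds for almost every tuple. By dominated convergence, for every disc $D$ and every $\varepsilon>0$,
\[
\big(\operatorname{area}\{z\in D:|\Phi_n(z)-\Phi(z)|>\varepsilon\}\big)^M\to0 .
\]
Now apply Lemma \ref{lem:pot}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:powers}]
The expression is defined at the tuple of identity matrices in every dimension, so Theorem \ref{thm:rat} applies. A circular element is $R$-diagonal, and its squared modulus has law $\gamma$. By \cite[Section 3]{HS}, inverses and powers of $R$-diagonal operators are $R$-diagonal, and so are products and sums of $*$-free ones. The law of the squared modulus is inverted under inversion, and it is multiplied by $\boxtimes$ under powers and free products. The symmetrized law of the modulus is added by $\boxplus$ under free sums. This identifies the limit.
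\end{proof}

\section{Appendix: Auxiliary Results}\label{sec:app}

\subsection{Standard Inequalities}
Comparison of volumes gives
\begin{equation}\label{eq:lattice}
\#\{y\in\mathbb Z^N:|y-y_0|\le r\}\le\big(C(1+r/\sqrt N)\big)^N .
\end{equation}
Talagrand's inequality \cite{Ta} states that if $\phi$ is convex and $1$-Lipschitz on $\R^N$ and $\varepsilon$ is a vector of independent random signs, then
\begin{equation}\label{eq:tal}
\PP\big(|\phi(\varepsilon)-\operatorname{median}\phi(\varepsilon)|\ge\lambda\big)\le4e^{-\lambda^2/16}.
\end{equation}
Esseen's inequality \cite{Es} states that for a random vector $Z$ in $\R^p$ and $\lambda>0$,
\begin{equation}\label{eq:ess}
\sup_g\PP(|Z-g|\le\lambda)\le C_p\lambda^p\int_{|y|\le1/\lambda}\big|\E e^{\mathrm i\langle y,Z\rangle}\big|\,dy .
\end{equation}

\subsection{A Small Ball Estimate}

\begin{lemma}\label{lem:sb}
Let $\eta_1,\dots,\eta_m$ be independent, each distributed as one of the vectors $\xi_{ab}$, $a<b$. Let $T_1,\dots,T_m$ be complex $p\times d$ matrices with $\sum_{i:\|T_i\|\le1/\delta}T_iT_i^*\ge\delta mI_p$. Then, for all $\lambda\ge1$,
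\[
\sup_g\PP\Big(\Big|\sum\nolimits_iT_i\eta_i-g\Big|\le\lambda\Big)\le C\big(\lambda/\sqrt m\big)^p,
\]
where $C$ depends only on $p$, $\delta$ and the arrays.
\end{lemma}

\begin{proof}
By conditioning, we may omit the terms with $\|T_i\|>1/\delta$. The real quadratic form $q(y):=\sum_i|\operatorname{Re}(y^*T_i)|^2$ on $\C^p$ satisfies $q(y)+q(\mathrm iy)\ge\delta m|y|^2$. Let $E'$ be the real span of its eigenvectors with eigenvalue below $\delta m/2$. Then $E'\cap\mathrm iE'=0$, so $\dim_\R E'\le p$. Hence $q(y)\ge\delta m|y|^2/2$ on a real subspace $E$ of dimension $p$.

Uniform square-integrability and the lower bound on the covariances give, by Taylor's formula, $|\E e^{\mathrm i\langle\theta,\eta_i\rangle}|\le e^{-c|\theta|^2}$ for $|\theta|\le c$. So the projection of $\sum_iT_i\eta_i$ onto $E$ has a characteristic function bounded by $e^{-c'm|y|^2}$ for $|y|\le c'$. Apply \eqref{eq:ess} with $\lambda/c'$ in place of $\lambda$, where we may assume $c'\le1$.
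\end{proof}

\end{document}
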